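\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bias}{\operatorname{bias}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Primes with a large least primitive root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g(p)$ be the least primitive root modulo a prime $p$. We prove that
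$g(p)\gg \log p\,\log_2p\,\log_3p$ for infinitely many $p$, where $\log_k$ is
the $k$th iterate of the logarithm. The largest order known before, even under
the Generalized Riemann Hypothesis, was $\log p\,\log_2p$. The proof needs a
fixed zero-free half-plane for the Hecke $L$-functions of cyclotomic fields,
which a recent theorem of OpenAI supplies. Under the Generalized Riemann
Hypothesis, any implied constant below $1/4$ is allowed.
\end{abstract}

\maketitle

\section{Introduction}\label{section-introduction}

For an odd prime $p$, let $g(p)$ be the least positive primitive root modulo
$p$, and let $n(p)$ be the least positive quadratic nonresidue. A square is
never a primitive root, so trivially
\begin{equation}\label{trivial}
g(p)\geq n(p).
\end{equation}
In 1949, Fridlender \cite{fridlender} and Sali\'e \cite{salie} showed that
$n(p)\gg\log p$ for infinitely many $p$, and Graham and Ringrose \cite{gr} later
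raised this to $\log p\,\log_3p$. Here $\log_k$ is the $k$th iterate of the
logarithm. In 1971, Montgomery \cite[Chapter 13]{montgomery} deduced from the
Generalized Riemann Hypothesis (GRH) that
\begin{equation}\label{montgomery-result}
n(p)\gg\log p\,\log_2p\qquad\text{for infinitely many }p.
\end{equation}
His argument works with any fixed zero-free half-plane for Dirichlet
$L$-functions, so the theorem of \cite{quasi} makes it unconditional.

The order in \eqref{montgomery-result} is believed to be the maximal order of
$n(p)$, so no further gain is expected from \eqref{trivial}. Primitive roots
should be harder to find than nonresidues when $p-1$ has many small prime
factors. Indeed, Bach \cite{bach} conjectured that the least \emph{prime}
primitive root $\hat g(p)\geq g(p)$ satisfies
\begin{equation}\label{bach-conjecture}
\limsup_{p\to\infty}\frac{\hat g(p)}{\log p\,(\log_2p)^2}=e^{\gamma}.
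\end{equation}
In the other direction, Shoup \cite{shoup} proved under GRH that
$g(p)\ll(\log p)^6$. To our knowledge it has remained open, even under GRH,
whether $g(p)$ or $\hat g(p)$ is $O(\log p\,\log_2p)$. We show that neither is.

Call a number $\delta\in(0,1/2]$ \emph{admissible} if, for every cyclotomic
field $K$ containing the twelfth roots of unity and every finite order Hecke
character $\chi$ of $K$, the function $L(s,\chi)$ has no zero with
$\Re s>1-\delta$. GRH for these $L$-functions says that $1/2$ is admissible. A
recent theorem of OpenAI (Theorem \ref{halfplane} below) says that $10^{-6}$ is
admissible. We prove the following.

\begin{theorem}\label{mainthm}
Let $\delta$ be admissible, and fix $c$ with $0<c<\delta/2$. As $X\to\infty$,
at least $X^{1-2c-o(1)}$ primes $p\in(X,2X)$ satisfy
\begin{equation}\label{size}
g(p)>c\,\log p\,\log_2p\,\log_3p.
\end{equation}
\end{theorem}

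\begin{corollary}\label{maincor}
We have
\[
\limsup_{p\to\infty}\frac{g(p)}{\log p\,\log_2p\,\log_3p}\geq5\cdot10^{-7}.
\]
Under GRH, the left side is at least $1/4$.
\end{corollary}

Theorem \ref{halfplane} is the only result that we take from a preprint, and it
is needed only for the first assertion of Corollary \ref{maincor}. If the
integers that are to fail to be primitive roots need not start at $1$, then
Weil's bound can replace the zero-free half-plane, and the prime can be
prescribed.

\begin{theorem}\label{runs}
Let $0<\eps<1/4$, and let $z$ be sufficiently large in terms of $\eps$. If $p$
is a prime and every prime up to $z$ divides $p-1$, then $[1,p-1]$ contains
$\lfloor(1/4-\eps)\log p\,\log_2z\rfloor$ consecutive integers none of which is
a primitive root modulo $p$.
\end{theorem}

Montgomery's argument forces each small prime $q$ to be a square modulo $p$.
Each such condition halves the supply of primes $p$, so only $O(\log X)$ of them
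can be imposed. For most $q$ we ask only that $q$ be an $\ell$th power for
\emph{some} prime $\ell\leq z$ dividing $p-1$, and we leave the choice of $\ell$
to a sieve weight. The cost of a condition then falls from a factor $2$ to a
factor $1+O(1/\log_2z)$, and $z$ can be a power of $\log X$.

The weight is adapted from work on long gaps between primes. Its coefficients,
proportional to $1/(\varphi(d)\log d)$, are those of OpenAI \cite{longgaps}, as
is the device of squaring a truncated product that vanishes when some coordinate
survives the sieve. See Radomskii \cite{radomskii} for a detailed account, and
Maynard \cite{maynard} for the underlying multidimensional sieve. We transfer
this construction from divisibility conditions to power residue symbols,
truncating by the size of the Fourier coefficients. Treating several ranges of
primes in different ways is modeled on the Erd\H{o}s--Rankin construction (see
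\cite{fgkmt}), and the use of Kummer fields follows Hooley \cite{hooley}.

We do not reach the order in \eqref{bach-conjecture}. In fact, Theorem
\ref{limit} shows that the character sum estimates we use cannot by themselves
improve \eqref{size} by more than a factor $O(\log_4p)$.

\subsection{Organization}
Sections \ref{section-notation} and \ref{section-preliminaries} contain notation
and quoted results. In Section \ref{section-symbols} we estimate sums of power
residue symbols over primes. Section \ref{section-reduction} derives Theorems
\ref{mainthm} and \ref{runs} from Theorem \ref{nounits}, a statement about
random vectors with small Fourier coefficients. That theorem is proved in
Section \ref{section-weights}, where the sieve weight is built. In Section
\ref{section-limit} we show that it is close to best possible.

\section{Notational conventions}\label{section-notation}

The letters $p$, $q$ and $\ell$ are reserved for rational primes. We put
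$\ex(t)=e^{2\pi it}$. A number field $K$ has degree $n_K$ and absolute
discriminant $d_K$, and $\Nm\mf a$ is the norm of an ideal $\mf a$. The von
Mangoldt function on ideals is written $\Lambda$. We fix a smooth function
$\Phi\geq0$ with compact support in $(1,2)$ and $\int\Phi=1$. Implied constants
may depend on $\Phi$, $c$ and $\eps$, but never on a number field.

For a function $F$ on $(\Z/M\Z)^N$, let $\langle F\rangle$ be its average, and
write
\[
F(x)=\sum_{r\in(\Z/M\Z)^N}\widehat F(r)\,\ex(r\cdot x/M),
\qquad
\|F\|_A=\sum_r|\widehat F(r)|.
\]
Then $\max|F|\leq\|F\|_A$ and $\|FG\|_A\leq\|F\|_A\|G\|_A$. The \emph{bias} of a
random vector $\bx\in(\Z/M\Z)^N$ is
\[
\bias(\bx)=\max_{r\neq0}\big|\E\,\ex(r\cdot\bx/M)\big|.
\]
Expanding $F$ in characters gives
\begin{equation}\label{transfer}
|\E F(\bx)-\langle F\rangle|\leq\bias(\bx)\,\|F\|_A.
\end{equation}
This is the usual way of exploiting small bias in the theory of
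pseudorandomness; see for instance \cite{dett}.

\section{Preliminaries}\label{section-preliminaries}

We use the prime number theorem and Mertens' estimates freely. The zero-free
half-plane mentioned in the introduction is \cite[Theorem 1.2]{artin}.

\begin{theorem}[OpenAI]\label{halfplane}
If $K$ is a cyclotomic field containing the twelfth roots of unity and $\chi$ is
a finite order Hecke character of $K$, then $L(s,\chi)$ has no zero with
$\Re s>1-10^{-6}$.
\end{theorem}

A zero-free half-plane enters our argument through the explicit formula.

\begin{lemma}\label{explicit}
Let $\chi$ be a primitive finite order Hecke character of a number field $K$,
with conductor $\mf f$, and put $Q=d_K\Nm\mf f$. Suppose that $0<\delta\leq1/2$
and that $L(s,\chi)$ has no zero with $\Re s>1-\delta$. Then for $X\geq2$,
\[
\sum_{\mf a}\Lambda(\mf a)\chi(\mf a)\Phi\Big(\frac{\Nm\mf a}{X}\Big)
=1_{\chi\text{ principal}}\,X+O\big(X^{1-\delta}(\log Q+n_K)\big).
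\]
\end{lemma}

\begin{proof}
We use two standard bounds \cite[Sections 5 and 6]{lo}. The number of nontrivial
zeros $\rho$ with $|\operatorname{Im}\rho-t|\leq1$, and the size of
$(L'/L)(-1/2+it,\chi)$, are both $O(\log Q+n_K\log(|t|+2))$, with absolute
constants. The Mellin transform $\widetilde\Phi$ is entire and decays rapidly in
vertical strips, and $\widetilde\Phi(1)=1$. The sum in the lemma equals
\[
-\frac1{2\pi i}\int_{(2)}\frac{L'}{L}(s,\chi)\,\widetilde\Phi(s)X^s\,ds.
\]
Move the contour to $\Re s=-1/2$. Any zero at $s=0$ has order at most $n_K$, so
we obtain
\[
1_{\chi\text{ principal}}\,X-\sum_\rho\widetilde\Phi(\rho)X^\rho+O(\log Q+n_K).
\]
Since $|X^\rho|\leq X^{1-\delta}$, the lemma follows from the bound on the
number of zeros.
\end{proof}

For Theorem \ref{runs} we need Weil's bound \cite[Theorem 11.23]{ik}.

\begin{lemma}\label{weil}
Let $\chi$ be a character modulo $p$ of order $M>1$. If a monic polynomial
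$h\in\mathbb F_p[T]$ has at most $N$ distinct roots and is not an $M$th power,
then $|\sum_{m\bmod p}\chi(h(m))|\leq(N-1)\sqrt p$.
\end{lemma}

Next come the inequalities of Hoeffding and Chernoff (see \cite{hoeffding}).

\begin{lemma}\label{tails}
If $Z$ is a sum of $N$ independent random variables with values in $[0,R]$, then
for $t>0$ each of the events $Z\geq\E Z+t$ and $Z\leq\E Z-t$ has probability at
most $\exp(-2t^2/(NR^2))$. If $Z$ is binomial and $0\leq\eta\leq1$, then
$\PR(Z\leq(1-\eta)\E Z)\leq\exp(-\eta^2\E Z/2)$.
\end{lemma}

The last two facts are used only in Section \ref{section-limit}. The first is a
consequence of hypercontractivity \cite[Chapter 10]{odonnell}. The second
follows from V.~A.~Markov's theorem that the coefficients of a bounded
polynomial are dominated by those of Chebyshev polynomials
\cite[Chapter 2]{rivlin}.

\begin{lemma}\label{hyper}
There is an absolute constant $C_0\geq1$ such that
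$(\E W^2)^{1/2}\leq C_0^k\,\E|W|$ whenever $W$ is a real polynomial of degree at
most $k$ in independent $\{0,1\}$-valued random variables with means in
$[1/3,1/2]$.
\end{lemma}

\begin{lemma}\label{markov}
If a real polynomial of degree at most $D$ is bounded in absolute value by $1$
on $[-1,1]$, then its $m$th coefficient is at most $D^m/m!$ in absolute value.
\end{lemma}

\section{Power residue symbols and Hecke $L$-functions}\label{section-symbols}

In this section $M$ is a positive multiple of $6$ and $X\geq M$. Let
$K=\Q(\ex(1/(2M)))$ and $\zeta=\ex(1/M)$. The field $K$ contains the twelfth
roots of unity, and
\[
n_K=\varphi(2M)\leq M,\qquad d_K\leq(2M)^{n_K}.
\]
Let $\mc P$ be the set of prime ideals of $K$ whose norm is a rational prime in
$(X,2X)$.

Suppose that $\mf p\in\mc P$ has norm $p$. As $p\nmid M$, the element $\zeta$ has
order $M$ modulo $\mf p$, and so $M\mid p-1$. For an integer $a$ prime to $p$,
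define $\iota_{\mf p}(a)\in\Z/M\Z$ by
\[
a^{(p-1)/M}\equiv\zeta^{\iota_{\mf p}(a)}\pmod{\mf p}.
\]
Then $\iota_{\mf p}(ab)=\iota_{\mf p}(a)+\iota_{\mf p}(b)$. If $a$ is a
primitive root, the left side has order $M$. Hence
\begin{equation}\label{test}
a\text{ is a primitive root modulo }p
\quad\Longrightarrow\quad
\iota_{\mf p}(a)\text{ is a unit of }\Z/M\Z.
\end{equation}
Put $\omega(\mf p)=\Phi(\Nm\mf p/X)\log\Nm\mf p$. For a positive integer $a$
with no prime factor above $X$, define
\[
S(a)=\sum_{\mf p\in\mc P}\omega(\mf p)\,\ex(\iota_{\mf p}(a)/M).
\]

\begin{lemma}\label{primesum}
If $\delta$ is admissible, then
\[
S(a)=1_{a\in(K^\times)^M}\,X+O\big(M^2X^{1-\delta}\log(aX)\big).
\]
\end{lemma}

\begin{proof}
Let $\alpha^M=a$ and $E=K(\alpha)$. The map $\sigma\mapsto\sigma(\alpha)/\alpha$
is an injective character of $\operatorname{Gal}(E/K)$. By Artin reciprocity it
corresponds to a primitive finite order Hecke character $\chi_a$ of $K$, which
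is principal exactly when $a\in(K^\times)^M$. Every $\mf p\in\mc P$ is prime to
$Ma$, and is therefore unramified in $E$. Its Frobenius element sends $\alpha$ to
$\alpha^{\Nm\mf p}$ modulo the primes above $\mf p$. It follows that
$\chi_a(\mf p)=\ex(\iota_{\mf p}(a)/M)$.

Let $\mf f$ be the conductor of $\chi_a$. The conductor--discriminant formula
gives $d_K\Nm\mf f\leq d_E$. The relative discriminant of $E/K$ divides the
discriminant $\pm M^Ma^{M-1}$ of $T^M-a$, and $[E:K]\leq M$. Therefore
\[
\log(d_K\Nm\mf f)\leq M\log d_K+n_KM\log(Ma)\ll M^2\log(Ma).
\]
Now apply Lemma \ref{explicit} to $\chi_a$. The sum there differs from $S(a)$
only by prime power ideals whose norm is below $2X$ and is not a rational prime.
These are powers of the at most $n_K\sqrt{2X}$ prime ideals above rational
primes $p<\sqrt{2X}$. They contribute $O(M\sqrt X\log X)$, which is acceptable
because $\delta\leq1/2$.
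\end{proof}

\section{Reduction to vectors of small bias}\label{section-reduction}

From now on $z$ is large and
\begin{equation}\label{mdef}
M=\prod_{\ell\leq z}\ell.
\end{equation}
Both theorems of the introduction are consequences of the next statement.

\begin{theorem}\label{nounits}
Let $0<\eps\leq1$, let $z$ be sufficiently large in terms of $\eps$, and let
$N\geq z$ be an integer. Put
\[
\beta=\exp\Big(-(2+\eps)\frac{N}{\log_2z}\Big).
\]
If $\bx$ is a random vector in $(\Z/M\Z)^N$ with $\bias(\bx)\leq\beta$, then with
probability at least $\beta$ no coordinate of $\bx$ is a unit.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm} assuming Theorem \ref{nounits}]
Let $X$ be large, and set
\[
y=c\log(2X)\log_2(2X)\log_3(2X),\qquad w=\log_2X,\qquad z=\sqrt{\log X}.
\]
Then $\log M\ll\sqrt{\log X}$, so $M=X^{o(1)}$. We use the notation of Section
\ref{section-symbols}. Divide the primes up to $y$ into three sets:
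\begin{align*}
\mc S&=\{q:q\leq w\},\\
\mc T&=\{q:w<q\leq y/w\},\\
\mc Q&=\{q:y/w<q\leq y\}=\{q_1,\dots,q_N\}.
\end{align*}
By the prime number theorem,
\begin{equation}\label{counts}
|\mc T|=o(\log X),\qquad N=(c+o(1))\log X\log_3X.
\end{equation}

We first impose fixed conditions at the primes of $\mc S$ and $\mc T$. Let
\[
\mc P_0=\{\mf p\in\mc P:\ \iota_{\mf p}(q)=0\text{ for all }q\in\mc S,\ \
\iota_{\mf p}(q)\text{ is even for all }q\in\mc T\}.
\]
Let $\mc A$ be the set of integers $\prod_{q\in\mc S\cup\mc T}q^{m_q}$ with
$0\leq m_q<M$ for $q\in\mc S$ and $m_q\in\{0,M/2\}$ for $q\in\mc T$. By
\eqref{counts},
\[
|\mc A|=M^{|\mc S|}2^{|\mc T|}=X^{o(1)}.
\]
Orthogonality of characters shows that for $\mf p\in\mc P$,
\[
1_{\mf p\in\mc P_0}=\frac1{|\mc A|}\sum_{a\in\mc A}\ex(\iota_{\mf p}(a)/M).
\]
Thus, for $r=(r_1,\dots,r_N)$ with $0\leq r_i<M$,
\begin{equation}\label{tdef}
T(r):=\sum_{\mf p\in\mc P_0}\omega(\mf p)\,
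\ex\Big(\frac1M\sum_{i=1}^Nr_i\iota_{\mf p}(q_i)\Big)
=\frac1{|\mc A|}\sum_{a\in\mc A}S\big(aq_1^{r_1}\cdots q_N^{r_N}\big).
\end{equation}
Each argument of $S$ here has logarithm $O(My)=X^{o(1)}$, so the error term in
Lemma \ref{primesum} is at most $X^{1-\delta+o(1)}$, uniformly in $a$ and $r$.

When $r=0$, all the main terms are nonnegative, and the one with $a=1$ equals
$X$. Hence
\begin{equation}\label{tzero}
T(0)\geq X/|\mc A|-X^{1-\delta+o(1)}\geq X^{1-o(1)}.
\end{equation}
Suppose instead that some $r_i\neq0$. Since $q_i>y/w>z$, the prime $q_i$ is
unramified in $K$. At a prime of $K$ above $q_i$, the number
$aq_1^{r_1}\cdots q_N^{r_N}$ has valuation $r_i$, so it is not an $M$th power in
$K$. There is then no main term in \eqref{tdef}, and
\begin{equation}\label{tnonzero}
|T(r)|\leq X^{1-\delta+o(1)}\qquad(r\neq0).
\end{equation}

Choose $\mf p\in\mc P_0$ at random with probability $\omega(\mf p)/T(0)$, and let
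\[
\bx=(\iota_{\mf p}(q_1),\dots,\iota_{\mf p}(q_N)).
\]
By \eqref{tzero} and \eqref{tnonzero}, $\bias(\bx)\leq X^{-\delta+o(1)}$. Fix
$\eps\in(0,1]$ with $(2+\eps)c<\delta$. Since $\log_2z\sim\log_3X$, it follows
from \eqref{counts} that $N\geq z$ and that the number $\beta$ of Theorem
\ref{nounits} is $X^{-(2+\eps)c+o(1)}$. So $\bias(\bx)\leq\beta$ for large $X$.
Call $\mf p\in\mc P_0$ \emph{good} if no $\iota_{\mf p}(q_i)$ is a unit. Theorem
\ref{nounits} gives
\[
\sum_{\mf p\text{ good}}\omega(\mf p)\geq\beta\,T(0)\geq X^{1-(2+\eps)c-o(1)}.
\]
The ideals above one rational prime contribute $O(M\log X)=X^{o(1)}$ to this
sum. As $\eps$ may be arbitrarily small, at least $X^{1-2c-o(1)}$ primes
$p\in(X,2X)$ lie below a good ideal.

It remains to check that $g(p)>y$ when $p$ lies below a good ideal $\mf p$. Let
$1\leq m\leq y$. If $m$ has no prime factor in $\mc Q$, then $\iota_{\mf p}(m)$ is
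even. Otherwise $m=q_im'$ for some $i$, with $m'<w$. All prime factors of $m'$
then lie in $\mc S$, so $\iota_{\mf p}(m)=\iota_{\mf p}(q_i)$. In neither case is
$\iota_{\mf p}(m)$ a unit, and by \eqref{test}, $m$ is not a primitive root. Since
$p<2X$, this proves \eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runs} assuming Theorem \ref{nounits}]
Let $N=\lfloor(1/4-\eps)\log p\,\log_2z\rfloor$. Since $M\mid p-1$, we have
$z\ll\log p$, and so $z\leq N\leq(\log p)^2$ when $z$ is large. Fix a character
$\chi$ modulo $p$ of order $M$, and write $\chi(m)=\ex(\iota(m)/M)$ for
$p\nmid m$. If $m$ is a primitive root, then $\iota(m)$ is a unit of $\Z/M\Z$.

Choose $m$ uniformly from $\{0,\dots,p-1-N\}$, and let
$\bx=(\iota(m+1),\dots,\iota(m+N))$. Apply Lemma \ref{weil} to
$\prod_i(T+i)^{r_i}$, where $0\leq r_i<M$ and $r\neq0$. Allowing for the $N$
omitted residues, we find that
\[
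\bias(\bx)\leq\frac{(N-1)\sqrt p+N}{p-N}=p^{-1/2+o(1)}.
\]
As $(2+\eps)(1/4-\eps)<1/2$, Theorem \ref{nounits} applies. It gives an $m$ for
which none of $m+1,\dots,m+N$ is a primitive root.
\end{proof}

\section{Sieve weights}\label{section-weights}

We now prove Theorem \ref{nounits}. Throughout this section $z$ is large in
terms of $\eps$, and $N\geq z$. We begin with a function of one variable that
has average $1$ and vanishes on the units. Put
\[
H=\sum_{1<d\leq z}\frac{\mu^2(d)}{\varphi(d)\log d}.
\]
The classical estimate $\sum_{d\leq t}\mu^2(d)/\varphi(d)=\log t+O(1)$ and
partial summation give
\begin{equation}\label{hsize}
H=\log_2z+O(1).
\end{equation}
Define a function $f$ on $\Z/M\Z$ through its Fourier coefficients: if $r$ has
additive order $d$, then
\begin{equation}\label{fdef}
\widehat f(r)=
\begin{cases}
1&\text{if }d=1,\\[2pt]
-\dfrac{\mu(d)}{H\varphi(d)\log d}&\text{if }1<d\leq z,\\[8pt]
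0&\text{if }d>z.
\end{cases}
\end{equation}
These coefficients are real and even in $r$, so $f$ is real. Let
$V=\langle f^2\rangle$.

\begin{lemma}\label{local}
The function $f$ vanishes at every unit of $\Z/M\Z$, and
$1\leq V\leq1+O(H^{-2})$. Every nonzero coefficient satisfies
$z^{-2}\leq|\widehat f(r)|\leq1$, and
\begin{equation}\label{entropy}
\sum_{r:\,\widehat f(r)\neq0}\widehat f(r)^2\log\frac1{|\widehat f(r)|}
\leq\frac1H+O\Big(\frac{\log H}{H^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The divisors of $M$ up to $z$ are exactly the squarefree integers $d\leq z$, and
for each of them there are $\varphi(d)$ elements $r$ of order $d$. If $x$ is a
unit, the sum of $\ex(rx/M)$ over these $r$ is a Ramanujan sum, equal to
$\mu(d)$. Hence
\[
f(x)=1-\frac1H\sum_{1<d\leq z}\frac{\mu^2(d)}{\varphi(d)\log d}=0.
\]
By Parseval's identity,
\[
V=1+\frac1{H^2}\sum_{1<d\leq z}\frac{\mu^2(d)}{\varphi(d)(\log d)^2}
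=1+O(H^{-2}).
\]
The bounds on the coefficients hold because $1\leq H\varphi(d)\log d\leq z^2$ for
$1<d\leq z$. Finally, since $\varphi(d)\leq d$, the left side of \eqref{entropy}
is at most
\[
\frac1{H^2}\sum_{1<d\leq z}\frac{\mu^2(d)}{\varphi(d)(\log d)^2}
\big(\log d+\log H+|\log_2d|\big).
\]
The term $\log d$ contributes exactly $1/H$. The other two contribute
$O(H^{-2}\log H)$, because the corresponding series over $d$ converge.
\end{proof}

The product
\[
F(x)=f(x_1)\cdots f(x_N)
\]
vanishes as soon as one coordinate of $x$ is a unit, and
$\langle F^2\rangle=V^N$. However, $\|F\|_A$ is too large for \eqref{transfer} to
be useful. We therefore discard the small Fourier coefficients. Set
\[
\eta=\frac{\eps}{10},\qquad
\tau=\exp\Big(-(1+2\eta)\frac NH\Big),\qquad
G(x)=\sum_{r:\,|\widehat F(r)|\geq\tau}\widehat F(r)\,\ex(r\cdot x/M).
\]
The function $G$ is again real.

\begin{lemma}\label{truncation}
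We have $\|G\|_A\leq V^N/\tau$ and $\langle(F-G)^2\rangle\leq V^N/(4N)$.
\end{lemma}

\begin{proof}
The first bound holds because
$\|G\|_A\leq\tau^{-1}\sum_r\widehat F(r)^2=V^N/\tau$.

For the second, choose $r$ at random with probability $\widehat F(r)^2/V^N$. As
$\widehat F(r)=\prod_i\widehat f(r_i)$, the coordinates $r_i$ are independent,
each with distribution $\widehat f^{\,2}/V$. Let
\[
Z=\log\frac1{|\widehat F(r)|}=\sum_{i=1}^N\log\frac1{|\widehat f(r_i)|}.
\]
By Lemma \ref{local}, the summands lie in $[0,2\log z]$, and
$\E Z\leq(1+\eta)N/H$. Parseval's identity and Lemma \ref{tails} now give
\[
\frac{\langle(F-G)^2\rangle}{V^N}
=\PR\Big(Z>(1+2\eta)\frac NH\Big)
\leq\exp\Big(-\frac{\eta^2N}{2H^2(\log z)^2}\Big).
\]
Since $H\leq\log z\leq\log N$, the right side is at most $1/(4N)$.
\end{proof}

Let $U$ be the indicator function of the units of $\Z/M\Z$. Our weight is
\begin{equation}\label{wdef}
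W(x)=G(x)^2\Big(1-\sum_{i=1}^NU(x_i)\Big).
\end{equation}

\begin{proposition}\label{weight}
If some coordinate of $x$ is a unit, then $W(x)\leq0$. Moreover, with $\beta$ as
in Theorem \ref{nounits},
\[
\langle W\rangle\geq\frac12,\qquad\|W\|_A\leq\frac1{4\beta}.
\]
\end{proposition}

\begin{proof}
The first claim is clear from \eqref{wdef}. If $U(x_i)=1$, then $F(x)=0$, and so
$G(x)^2U(x_i)\leq(F(x)-G(x))^2$ for all $x$ and $i$. The functions $G$ and $F-G$
are orthogonal. Hence, by Lemma \ref{truncation},
\[
\langle W\rangle
\geq\langle G^2\rangle-N\langle(F-G)^2\rangle
=V^N-(N+1)\langle(F-G)^2\rangle
\geq\frac{V^N}2\geq\frac12.
\]

Next, $U(x)=\prod_{\ell\leq z}(1-1_{\ell\mid x})$, and each function
$1_{\ell\mid x}$ has $A$-norm $1$. Thus $\|U\|_A\leq2^{\pi(z)}$, and Lemma
\ref{truncation} gives
\begin{align*}
\log\|W\|_A
&\leq2N\log V+2\log(1/\tau)+\log\big(1+N2^{\pi(z)}\big)\\
&\leq(2+4\eta)\frac NH+O\Big(\frac N{H^2}+\log N+\frac z{\log z}\Big).
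\end{align*}
The error term is $o(N/H)$ as $z\to\infty$, uniformly for $N\geq z$. Since
$4\eta<\eps$, the bound $\|W\|_A\leq1/(4\beta)$ follows from \eqref{hsize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nounits}]
By \eqref{transfer} and Proposition \ref{weight},
\[
\E W(\bx)\geq\frac12-\beta\|W\|_A\geq\frac14.
\]
On the other hand, $W\leq1/(4\beta)$ everywhere, and $W(\bx)\leq0$ when some
coordinate of $\bx$ is a unit. So the probability that no coordinate is a unit
is at least $\beta$.
\end{proof}

This completes the proofs of Theorems \ref{mainthm} and \ref{runs}. Corollary
\ref{maincor} follows on taking $\delta=10^{-6}$, by Theorem \ref{halfplane}, or
$\delta=1/2$ under GRH.

\section{The limit of the method}\label{section-limit}

No other choice of weight can improve Theorem \ref{nounits} by much.

\begin{theorem}\label{limit}
There is an absolute constant $c_0>0$ with the following property. For all large
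$z$ and all $N\geq z$, there is a random vector $\bx\in(\Z/M\Z)^N$ that always
has a unit coordinate and satisfies
\[
\bias(\bx)\leq\exp\Big(-\frac{c_0N}{\log_2z\,\log_3z}\Big).
\]
\end{theorem}

In Section \ref{section-reduction}, the condition $M\mid p-1$ forces
$z\ll\log X$. For any fixed $C$, the bound above is then smaller than $X^{-C}$
once $N$ exceeds a large multiple of $\log X\log_3X\log_4X$. Thus an argument
that uses only a power saving for the bias of the vector
$(\iota_{\mf p}(q_i))_i$ cannot take $y$ beyond
$O(\log X\log_2X\log_3X\log_4X)$.

To prove Theorem \ref{limit}, cut the sequence of odd primes into consecutive
runs $I_1,I_2,\dots$, each as short as possible subject to
\[
v_j:=\prod_{\ell\in I_j}\Big(1-\frac1\ell\Big)\leq\frac12.
\]
Then $1/3<v_j\leq1/2$. Put $\sigma_0=1$ and $\sigma_j=v_1\cdots v_j$. Let $J$ be
least such that $I_1,\dots,I_J$ contain all odd primes up to $z$. By Mertens'
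theorem, there is an absolute constant $c_1>0$ for which
\begin{equation}\label{blocks}
J\asymp\log_2z,\qquad\sigma_J\asymp\frac1{\log z},\qquad
\log(\ell-1)\geq\frac{c_1}{\sigma_j}\quad(\ell\in I_j).
\end{equation}
Set
\[
n=\lceil N/4\rceil,\qquad B=\frac n{32J\log J}.
\]
Let $b_{ij}$, for $i\leq n$ and $j\leq J$, be independent $\{0,1\}$-valued random
variables with $\E b_{ij}=v_j$. We call $(b_{ij})_{i\leq n}$ the $j$th
\emph{block}. Let $\mc W$ be the real span of the multilinear monomials whose
degrees $m_1,\dots,m_J$ in the blocks satisfy
\begin{equation}\label{degree}
\sum_{j=1}^J\frac{m_j}{\sigma_j}\leq B.
\end{equation}
Monomials in the $b_{ij}$ and monomials in the centered variables $b_{ij}-v_j$
give the same space, and we expand in the latter. Let $\mc E$ be the event that
there is no $i$ with $b_{i1}=\dots=b_{iJ}=1$.

\begin{lemma}\label{spread}
For every $W\in\mc W$ we have $\E(|W|1_{\mc E})\leq\frac12\E|W|$.
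\end{lemma}

\begin{proof}
We first cover $\mc E$ by a small number of large deviation events. Let $n_j$ be
the number of $i$ with $b_{i1}=\dots=b_{ij}=1$, and put
$u_j=(n_j/(\sigma_jn))^{1/2}$, so that $u_0=1$. Given the first $j-1$ blocks,
$n_j$ is binomial with mean $\sigma_jnu_{j-1}^2$. If $u_{j-1}-u_j\geq t>0$, then
$t\leq u_{j-1}$ and $n_j$ is at most $1-t/u_{j-1}$ times this mean. By Lemma
\ref{tails},
\begin{equation}\label{drop}
\PR\big(u_{j-1}-u_j\geq t\mid\text{blocks }1,\dots,j-1\big)
\leq\exp(-\sigma_jnt^2/2).
\end{equation}
On $\mc E$ we have $u_J=0$, and hence
$\sum_j\lfloor2J\max(u_{j-1}-u_j,0)\rfloor\geq J$. So $\mc E$ is covered by the
events
\[
\mc E_a=\Big\{u_{j-1}-u_j\geq\frac{a_j}{2J}\text{ for all }j\text{ with }a_j>0\Big\},
\]
where $a$ runs over the at most $4^J$ vectors of $J$ nonnegative integers with
sum $J$.

Fix $a$, and let $\mc J=\{j:a_j>0\}$. For $j\in\mc J$ put $k_j=\sigma_jBa_j/J$,
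and let $P_j$ be the projection of $\mc W$ that keeps the monomials of degree at
most $k_j$ in block $j$. Since $\sum_{j\in\mc J}k_j/\sigma_j=B$, no monomial
satisfying \eqref{degree} has $m_j>k_j$ for all $j\in\mc J$. Therefore
$\prod_{j\in\mc J}(1-P_j)W=0$, and
\begin{equation}\label{expand}
|W|\leq\sum_{\emptyset\neq\mc I\subseteq\mc J}|P_{\mc I}W|,
\qquad P_{\mc I}=\prod_{j\in\mc I}P_j.
\end{equation}

Next we bound $P_j$ in the $L^1$ norm. Write $W=\sum_mW_m$ according to the
degree $m$ in block $j$, so that $m\leq D:=\sigma_jB$. The map
$W\mapsto\sum_mt^mW_m$ acts on each variable of block $j$ by
$h\mapsto th+(1-t)\E h$. For $|t|\leq1/2$ this operation is positive, because
$1/3<v_j\leq1/2$, and it preserves expectations. Hence
$\E|\sum_mt^mW_m|\leq\E|W|$ for $|t|\leq1/2$. Pairing with the sign of a given
$W_m$ and applying Lemma \ref{markov} after rescaling, we get
$\E|W_m|\leq\frac{(2D)^m}{m!}\E|W|$. As $1\leq D/k_j\leq J$,
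\begin{equation}\label{projection}
\E|P_jW|\leq\sum_{m\leq k_j}\frac{(2D)^m}{m!}\,\E|W|
\leq\Big(\frac{2eD}{k_j}\Big)^{k_j}\E|W|\leq(6J)^{k_j}\,\E|W|.
\end{equation}

Now fix a nonempty $\mc I\subseteq\mc J$, and put $k=\sum_{j\in\mc I}k_j$.
Condition on the blocks outside $\mc I$, and reveal those in $\mc I$ in
increasing order. By \eqref{drop} and the inequality $a_j^2\geq a_j$, the
conditional probability of $\mc E_a$ is at most
\[
\prod_{j\in\mc I}\exp\Big(-\frac{\sigma_jna_j}{8J^2}\Big)
=\exp\Big(-\frac{kn}{8BJ}\Big)=J^{-4k}.
\]
The polynomial $P_{\mc I}W$ has degree at most $k$ in the blocks of $\mc I$. We
apply the Cauchy--Schwarz inequality and Lemma \ref{hyper} in these blocks,
average over the others, and then use \eqref{projection} for each $j\in\mc I$.
For large $z$ this gives
\[
\E\big(|P_{\mc I}W|1_{\mc E_a}\big)
\leq J^{-2k}C_0^k\,\E|P_{\mc I}W|
\leq\Big(\frac{6C_0}J\Big)^k\E|W|\leq e^{-k}\,\E|W|.
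\]
By \eqref{blocks} and $N\geq z$, we have $k\geq\sigma_JB/J\geq3J$. Summing
\eqref{expand} over $a$, we conclude that
$\E(|W|1_{\mc E})\leq8^Je^{-3J}\E|W|\leq\frac12\E|W|$.
\end{proof}

We pass from Lemma \ref{spread} to a probability distribution by duality, as is
standard in the study of bounded independence (compare \cite{ah}).

\begin{proof}[Proof of Theorem \ref{limit}]
Lemma \ref{spread} gives $|\E(W1_{\mc E})|\leq\E(|W|1_{\mc E^c})$ for
$W\in\mc W$. By the Hahn--Banach theorem, there is a function $h$ of
$b=(b_{ij})$, supported on $\mc E^c$, with $|h|\leq1$ and
$\E(hW)=\E(W1_{\mc E})$ for all $W\in\mc W$. The function
$\Delta=1_{\mc E^c}+h$ takes values in $[0,2]$, vanishes on $\mc E$, and
satisfies
\begin{equation}\label{moments}
\E(\Delta W)=\E W\qquad(W\in\mc W).
\end{equation}
In particular $\E\Delta=1$.

Let $M'$ be the product of the primes in $I_1,\dots,I_J$. For
$x\in(\Z/M'\Z)^n$, let $b_{ij}(x)$ be $1$ if no prime of $I_j$ divides $x_i$, and
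$0$ otherwise. For uniform $x$, these variables have the distribution used
above. Let $\bx'$ have density $\Delta(b(x))$ with respect to the uniform
measure. Then $\bx'$ always has a unit coordinate.

Consider a nontrivial character $\chi$ of $(\Z/M'\Z)^n$ whose components have
orders $d_1,\dots,d_n$. Let $m_j$ be the number of $i$ for which $d_i$ has a
prime factor in $I_j$. By the Chinese remainder theorem, the conditional
expectation of $\chi$ given $b$, under the uniform measure, is a function of only
$m_j$ variables from each block $j$. It is real because $b(-x)=b(x)$. If
\eqref{degree} holds, this function lies in $\mc W$, and \eqref{moments} gives
$\E\chi(\bx')=\langle\chi\rangle=0$.

Suppose that \eqref{degree} fails. The density of $\bx'$ is unchanged when each
coordinate is multiplied by a unit, so it has the same Fourier coefficient at
$\prod_i\varphi(d_i)$ different characters. By \eqref{blocks},
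$\prod_i\varphi(d_i)\geq\exp(c_1\sum_jm_j/\sigma_j)>e^{c_1B}$. Parseval's identity
then gives $|\E\chi(\bx')|^2\leq4e^{-c_1B}$. In all cases, therefore,
\begin{equation}\label{oddbias}
\bias(\bx')\leq2e^{-c_1B/2}.
\end{equation}

It remains to include the prime $2$. We define a random vector in
$(\Z/2M'\Z)^N$ as follows. Its reduction modulo $2$ is uniform among the vectors
with at least $n$ odd coordinates. Modulo $M'$, its first $n$ odd coordinates
are an independent copy of $\bx'$, and its other coordinates are independent and
uniform. This vector always has a unit coordinate. A character that depends on
the reduction modulo $M'$ has expectation at most $2e^{-c_1B/2}$ in absolute
value, as we see by conditioning on the reduction modulo $2$ and using
\eqref{oddbias}. Any other nontrivial character has expectation at most
$2e^{-N/8}$ in absolute value, since by Lemma \ref{tails} we excluded a
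proportion at most $e^{-N/8}$ of the vectors modulo $2$. Finally, let $\bx$ be
the reduction of this vector modulo $M$, which divides $2M'$. Since
$B\gg N/(\log_2z\,\log_3z)$, the vector $\bx$ has the required properties.
\end{proof}

\end{document}
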